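\documentclass[runningheads]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ad}{\mathcal{A}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\pw}{\mathsf{pw}}
\newcommand{\Hom}{\mathsf{hom}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\att}{\operatorname{att}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\halt}{\mathrm{halt}}
\newcommand{\cls}[1]{\ensuremath{\mathsf{#1}}}

\title{On the Hardness of Approximate Graph Recognition by Path-Like and Tree-Like Homomorphism Counts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{On the Hardness of Approximate Graph Recognition}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Homomorphism counts over graphs of treewidth at most $k$ characterize the $k$-dimensional Weisfeiler--Leman refinement ($k$-WL), as shown by Dvo\v{r}\'ak [JGT 2010].
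Over graphs of pathwidth at most $k$ they characterize simplicial walk refinement (SW), as shown by \v{C}ern\'y [LATIN 2026].
Both can be tested in time $n^{\OO(k)}$.

We prove that both stay hard when the width only has to be approximated.
For some $\varepsilon>0$, it is \cls{PSPACE}-hard to tell pairs of $n$-vertex graphs distinguished at pathwidth $k$ from pairs not distinguished even at treewidth $kn^{\varepsilon}$.
With treewidth on both sides, the problem is \cls{EXPTIME}-hard.
In particular, SW equivalence is \cls{PSPACE}-complete.
For fixed $C$ and large fixed $k$, every test whose power lies between $k$-WL and $Ck$-WL needs time $n^{\Omega(k/C^2)}$, unconditionally.
This includes the Lasserre hierarchy for graph isomorphism.
Moreover, some graphs distinguished by $k$-WL resist $Ck$-WL for $n^{\Omega(k/C^2)}$ rounds.

These results follow from one condensation theorem.
It turns an exponentially large system of parity equations into a polynomial one, and preserves a polynomial gap in refutation width.
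\end{abstract}

\section{Introduction}\label{sec:intro}

Graph invariants are usually organized in hierarchies, where each level recognizes more properties than the previous one and costs more to compute.
The standard example is the Weisfeiler--Leman refinement.
Its level $k$ recognizes the same properties as counting logic with $k+1$ variables~\cite{CFI}, and as homomorphism counts over graphs of treewidth at most $k$~\cite{Dvo,DGR}.
Other hierarchies, coming from optimization or from graph learning, are routinely measured against it.
Often they agree with WL only up to a constant factor in the level~\cite{RS}.

Path-like recognition has a hierarchy of its own.
\v{C}ern\'y~\cite{Cer} showed that homomorphism counts over graphs of pathwidth at most $k$ carry the same information as the numbers of $1$-colored $k$-simplicial walks, and computed a canonical form for them in time $\OO(kn^{3k})$.
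They also correspond to restricted-conjunction counting logic~\cite{MS}.
For fixed $k$ they can be compared in $\cls{NC}^2$~\cite{CS}, whereas WL is \cls{P}-complete~\cite{Gro}.

For either hierarchy, one would like to obtain the power of level $k$ without paying $n^{\Omega(k)}$.
A cheaper invariant need not coincide with level $k$ to be useful, as it does no harm if it distinguishes more graphs.
This paper rules out such shortcuts over a wide range of levels.
Write $\pw(G,H)$ for the least pathwidth of a graph $F$ with $\Hom(F,G)\ne\Hom(F,H)$, and $\tw(G,H)$ for the least treewidth of such a graph.
Both are $\infty$ for isomorphic graphs, and $\tw(G,H)\le\pw(G,H)$.
Firstly, we show that neither number can be approximated within a polynomial factor.

\begin{theorem}\label{thm:gap}
There is $\varepsilon>0$ such that the following holds under polynomial-time many-one reductions, for inputs consisting of $n$-vertex graphs $G,H$ and an integer $k$.
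\begin{enumerate}[label=(\roman*)]
\item It is \cls{PSPACE}-hard to distinguish $\pw(G,H)\le k$ from $\tw(G,H)>kn^{\varepsilon}$.
\item It is \cls{EXPTIME}-hard to distinguish $\tw(G,H)\le k$ from $\tw(G,H)>kn^{\varepsilon}$.
\end{enumerate}
\end{theorem}

Together with \cite[Theorem~1 and Corollary~1]{Cer} and an upper bound from automata theory, this settles the complexity of path-like recognition.

\begin{corollary}\label{cor:sw}
Given $G$, $H$ and $k$, it is \cls{PSPACE}-complete to decide the following equivalent conditions:
\begin{enumerate}[label=(\roman*)]
\item $G$ and $H$ have the same homomorphism counts over pathwidth at most $k$.
\item $G$ and $H$ have the same numbers of $1$-colored $k$-simplicial walks.
\item $G$ and $H$ satisfy the same sentences of restricted-conjunction counting logic with $k+1$ variables.
\end{enumerate}
\end{corollary}

Secondly, we treat fixed levels.
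Time refers to deterministic multitape Turing machines, and ETH is the exponential time hypothesis.

\begin{theorem}\label{thm:fixed}
There is $\delta>0$ such that for all integers $C\ge1$ and $k\ge C^2/\delta$:
\begin{enumerate}[label=(\roman*)]
\item No algorithm distinguishes $\tw(G,H)\le k$ from $\tw(G,H)>Ck$ in time $\OO(n^{\delta k/C^2})$.
\item If ETH holds, then no algorithm distinguishes $\pw(G,H)\le k$ from $\tw(G,H)>Ck$ in time $\OO(n^{\delta k/C^2})$.
\item For infinitely many $n$, there are $n$-vertex graphs that $k$-WL distinguishes, but that $Ck$-WL does not distinguish within $n^{\delta k/C^2}$ rounds.
\end{enumerate}
\end{theorem}

Parts (i) and (iii) use no hypothesis.
Because of the gap, the lower bounds pass to every hierarchy that agrees with WL up to a constant factor.

\begin{corollary}\label{cor:sandwich}
Let $\equiv_1,\equiv_2,\dots$ be relations on graphs, and suppose that for some constant $C$ and all $k$,
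\[
\tw(G,H)>Ck\quad\Longrightarrow\quad G\equiv_kH\quad\Longrightarrow\quad\tw(G,H)>k/C-1 .
\]
Then deciding $\equiv_k$ is \cls{EXPTIME}-hard when $k$ is part of the input, and needs time $n^{\Omega(k)}$ for every sufficiently large fixed $k$.
\end{corollary}

By Roberson and Seppelt~\cite{RS}, this applies to feasibility of the $k$-th level of the Lasserre hierarchy for graph isomorphism, with or without non-negativity constraints.
Finally, one component of our proof shows that among minor-closed classes of bounded treewidth, only the path-like ones admit parallel algorithms, unless $\cls{P}=\cls{NC}$.

\begin{theorem}\label{thm:parallel}
Let $\mathcal F$ be a graph class of bounded treewidth that contains all trees.
Then homomorphism indistinguishability over $\mathcal F$ is \cls{P}-hard under logspace reductions.
Consequently, over a minor-closed class of bounded treewidth, the problem is in $\cls{NC}^2$ if the class has bounded pathwidth, and is \cls{P}-hard otherwise.
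\end{theorem}

\paragraph{Related work.}
Grohe~\cite{Gro} proved that $k$-WL equivalence is \cls{P}-complete for fixed $k$.
For variable $k$, \cls{coNP}-hardness was shown in~\cite{Sep,LRS}.
Two recent preprints of OpenAI prove \cls{EXPTIME}-completeness~\cite{OA1} and an unconditional time bound $n^{\Omega(k)}$~\cite{OA2}, as Berkholz~\cite{Ber} had done for existential pebble games.
These results are stated for the exact relation of $k$-WL equivalence, so they do not cover a relation that is only known to lie between two levels.
We are not aware of an earlier gap version, nor of an earlier \cls{PSPACE}-hardness result for pathwidth.

Hardness condensation is due to Razborov~\cite{Raz}.
It gives round lower bounds for WL on structures whose arity grows with $k$~\cite{BN,GLN}.
On graphs, Grohe, Lichter, Neuen and Schweitzer~\cite{GLNS} proved a bound of $\Omega(n^{k/2})$ rounds.
De Rezende et al.~\cite{RFJNP} allowed $c-1$ additional dimensions for $c<k$, with exponent $k/(c+1)$.
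That exponent is constant when the dimension nearly doubles, while in Theorem~\ref{thm:fixed}(iii) it stays linear in $k$.

We use several known ideas.
The passage from parity equations to graphs is that of Cai, F\"urer and Immerman~\cite{CFI}, analyzed through homomorphism counts as by Roberson~\cite{Rob}.
Constraining the power sums of superposed Reed--Solomon codewords is an idea we take from the recent proof of polynomial-factor hardness for the nearest codeword and closest vector problems~\cite{OA3}, and decoding by Hankel ranks goes back to Peterson~\cite{Pet}.
Undirected configuration graphs come from~\cite{LP}.
Lemma~\ref{lem:rules} is a width-by-expansion argument in the manner of~\cite{BW}, applied to the designs of~\cite{NW}.

The paper proceeds as follows.
Section~\ref{sec:code} introduces a code whose sparse words can be decoded additively.
Section~\ref{sec:cond} uses it to prove the condensation theorem, and Section~\ref{sec:hard} derives Theorems~\ref{thm:gap}--\ref{thm:parallel}.
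The two \emph{propositions} are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite, simple and uncolored.
A graph $F$ \emph{distinguishes} $G$ and $H$ if $\Hom(F,G)\ne\Hom(F,H)$.
Logarithms are binary.

\subsubsection{WL refinement.}
For $k\ge1$, the refinement $k$-WL distinguishes $G$ and $H$ if and only if $\tw(G,H)\le k$~\cite{Dvo,DGR}.
We also need a quantitative form.
If $k$-WL distinguishes the graphs after $r$ rounds, then so does a counting sentence with $k+1$ variables and quantifier rank at most $r+k$~\cite{CFI}.
Hence so does a graph with a $(k+1)$-pebble forest cover of depth at most $r+k$~\cite{DJR,FSS}.
Such a graph has a rooted tree decomposition of width at most $k$ and height at most $r+k+1$.

\begin{proposition}\label{prop:pspace}
Given $G$, $H$ and $k$, one can decide in polynomial space whether $\pw(G,H)\le k$.
\end{proposition}

\subsubsection{Parity systems.}
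Let $X$ be a set of variables and $\bot$ an extra symbol.
A \emph{form} $\lambda$ is a vector in $\F_2^{X\cup\{\bot\}}$, written as a sum, and its \emph{size} $|\lambda|$ is the number of its nonzero coordinates.
It stands for the equation $\lambda=0$ with $\bot=1$.
A \emph{system} is a finite family of forms, called \emph{axioms}.

A \emph{derivation} is a sequence of \emph{lines}, each of which is zero, an axiom, or the sum of two earlier lines.
Its \emph{width} is the largest size of a line.
Zero and axioms have \emph{depth} $0$, and the depth of a sum exceeds the larger depth of its summands by one.
Every line is the sum of its \emph{chain}, the set of axioms that contribute to it an odd number of times.
A \emph{refutation} is a derivation of $\bot$.
It is \emph{linear} if it adds one axiom at a time to a running sum.
It is \emph{unit} if every sum has a summand with at most one variable.

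Consider a substitution that sends each variable to a variable, to $\bot$ or to $0$.
If it sends every axiom of one system to an axiom of another or to zero, then it maps refutations to refutations without increasing width or depth.

\begin{proposition}\label{prop:graphs}
From a system with $s$ axioms, each containing between one and four variables, one can compute in logarithmic space two graphs $G$ and $H$, with the same number $n\le16s$ of vertices, such that:
\begin{enumerate}[label=(\roman*)]
\item If there is a refutation of width $c$, then $\tw(G,H)\le2c$.
If it is linear, then $\pw(G,H)\le c+4$.
If it is unit, then a tree distinguishes $G$ and $H$.
\item If $G$ and $H$ are distinguished by a graph with a rooted tree decomposition of width at most $K$ and height at most $D$, then there is a refutation of width at most $4K+5$ and depth at most $(4K+5)(D+1)$.
\end{enumerate}
\end{proposition}

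\subsubsection{Programs.}
Let $\Sigma$ be a finite field of characteristic two.
A \emph{program} with $d$ cells has a finite set $Q$ of states, among them start states $s_1,s_2,s_3$ and a state $\halt$.
Each state $q\ne\halt$ scans a cell $i(q)\in\{0,\dots,d-1\}$.
For each $\sigma\in\Sigma$ it has one transition $(q,\sigma)\mapsto(q',\sigma')$, which overwrites the scanned symbol $\sigma$ by $\sigma'$ and enters $q'$.
We identify a \emph{tape} $a\in\Sigma^d$ with the polynomial $\sum_j a_jZ^j$.
A \emph{configuration} is a pair of a state and a tape.

Let $\langle a\rangle$ be $\bot$ if $a=0$, the zero form if $a=1$, and a variable named $a$ otherwise.
Suppose that from every configuration $(s_j,e)$ the program halts, say with tape $a_j(e)$.
Then it \emph{presents} the system with axioms
\[
\langle a_1(e)\rangle+\langle a_2(e)\rangle+\langle a_3(e)\rangle\qquad(e\in\Sigma^d).
\]
A Turing machine with a fixed read-only input $x$ and a binary work tape of length $d\log|\Sigma|$ is a program with $\OO((|x|+1)\,d\log|\Sigma|)$ states.
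Indeed, the head positions go into the state and $x$ goes into the transitions.

\section{Power-Sum Codes}\label{sec:code}

This section constructs a binary linear code that contains the graphs of low-degree polynomials.
Sparse codewords need not be sums of such graphs.
We show that they nevertheless have a well-defined polynomial part, and that this part is additive.

In this section and the next, we fix integers $L,d\ge1$ and $w$, and a field $\Sigma$ of characteristic two, such that
\begin{equation}\label{eq:param}
|\Sigma|\;\ge\;w\;\ge\;2^{22}L^2d .
\end{equation}
Let $\F=\Sigma\oplus\theta\Sigma$ be the quadratic extension of $\Sigma$, and fix $T\subseteq\Sigma$ with $|T|=w$.
An \emph{address} is a polynomial in $\F[Z]$ of degree less than $d$.
The addresses form a space $\Ad$.
For $U\in\{0,\Sigma,\theta\Sigma,\F\}$, let $\Ad_U$ consist of the addresses with all coefficients in $U$.
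Thus $\Ad_\Sigma$ is the set of tapes.

A \emph{word} is a subset $c\subseteq T\times\F$, and words are added by symmetric difference.
For $t\in T$ and $f\in\Ad$, we write
\begin{gather*}
c_t=\{u\mid(t,u)\in c\},\qquad [f]=\{(t,f(t))\mid t\in T\},\\
c^f=\{(t,u+f(t))\mid(t,u)\in c\}.
\end{gather*}

\begin{definition}[Power-sum code]\label{def:code}
Let $\ell=256L$.
The code $\Co$ consists of the words $c$ such that for every $0\le e<2\ell$ there is a polynomial $P_e\in\F[Z]$ of degree at most $ed$ with
\[
P_e(t)=\sum_{u\in c_t}u^e\qquad\text{for all }t\in T,
\]
where $0^0=1$.
A word is \emph{light} if it belongs to $\Co$ and has at most $16Lw$ elements.
\end{definition}

The code $\Co$ is $\F_2$-linear and contains $[f]$ for every address $f$.
Its parity checks can be computed in time polynomial in $|\Sigma|$ by Gaussian elimination.
It is also closed under $c\mapsto c^f$, because the $e$-th power sum of $c^f$ is given by $\sum_{j}\binom ej f^{e-j}P_j$, which has degree at most $ed$.

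\begin{lemma}\label{lem:dichotomy}
If $c$ is light and $f$ is an address, then $|c\cap[f]|\le w/8$ or $|c\cap[f]|\ge7w/8$.
\end{lemma}
\begin{proof}
Replacing $c$ by $c^f$, we may assume $f=0$.
Consider the $\ell\times\ell$ Hankel matrices
\[
M=(P_{i+j})_{0\le i,j<\ell}\qquad\text{and}\qquad M'=(P_{i+j+1})_{0\le i,j<\ell}
\]
over $\F[Z]$, and let $r$ and $r'$ be their ranks over $\F(Z)$.
Every minor has degree at most $2\ell^2d$.
Hence $\rk M(t)=r$ and $\rk M'(t)=r'$ hold for all but at most $4\ell^2d\le w/16$ points $t\in T$.
Moreover, $|c_t|\le\ell$ holds for all but at most $16Lw/\ell=w/16$ points.

Let $t$ be any of the remaining points, of which there are at least $7w/8$.
The Vandermonde matrix $V=(u^j)_{u\in c_t,\,0\le j<\ell}$ has full row rank, and
\[
M(t)=V^\top V,\qquad M'(t)=V^\top\operatorname{diag}(u\mid u\in c_t)\,V .
\]
As $V$ is surjective and $V^\top$ is injective, we obtain $r=|c_t|$ and $r'=|c_t\setminus\{0\}|$.
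So $0\in c_t$ holds exactly when $r\ne r'$, and this condition does not depend on $t$.
\qed\end{proof}

For a light word $c$, define its \emph{decoding} as
\[
\dec(c)=\{f\in\Ad\mid|c\cap[f]|\ge7w/8\}.
\]
Clearly $\dec(c^b)=\{f+b\mid f\in\dec(c)\}$ for every address $b$.

\begin{lemma}\label{lem:dec}
Let $c$ be light.
\begin{enumerate}[label=(\roman*)]
\item We have $|\dec(c)|\le2|c|/w$.
\item If $c\subseteq T\times U$ with $U\in\{0,\Sigma,\theta\Sigma,\F\}$, then $\dec(c)\subseteq\Ad_U$.
\item If $c$ is a sum of words $c^{(1)},\dots,c^{(m)}\in\Co$ with $\sum_i|c^{(i)}|\le16Lw$, then $\dec(c)$ is the symmetric difference of the sets $\dec(c^{(i)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), suppose that $\dec(c)$ contains $r=\lfloor2|c|/w\rfloor+1\le32L+1$ addresses.
The graph of each shares at most $32Ld\le w/8$ points with the other $r-1$ graphs.
Hence $|c|\ge3rw/4>|c|$, a contradiction.

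For (ii), every $f\in\dec(c)$ takes values in the $\Sigma$-subspace $U$ at $d$ or more points of $T\subseteq\Sigma$.
Lagrange interpolation gives $f\in\Ad_U$.

For (iii), all partial sums are light, so it suffices to treat $m=2$.
Fix $f$, and let $\gamma$ be one of $c^{(1)},c^{(2)},c$.
By Lemma~\ref{lem:dichotomy}, the conditions $f(t)\in\gamma_t$ and $f\in\dec(\gamma)$ are equivalent for all but at most $w/8$ points $t$.
Some $t$ is therefore exceptional for none of the three words.
At this point, the condition $f(t)\in\gamma_t$ is additive in $\gamma$.
\qed\end{proof}

\section{Condensation of Parity Systems}\label{sec:cond}

In this section, we replace a presented system, which may have $|\Sigma|^d$ variables, by an explicit one.
Every old variable is stored as a sum of $w$ new variables.
Width grows by a factor of about $w$, and we prove that it cannot grow by much less, up to the threshold $Lw$.

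\begin{theorem}[Condensation]\label{thm:cond}
Let a program with state set $Q$ and $d$ cells over $\Sigma$ present a system $\Ex$, and let $L$ and $w$ satisfy~\eqref{eq:param}.
In time polynomial in $|Q|\cdot|\Sigma|$, one can compute a system $\Ex'$ with between one and four variables per axiom such that:
\begin{enumerate}[label=(\roman*)]
\item If $\Ex$ has a refutation of width $c$, then $\Ex'$ has a refutation of width at most $(c+8)w$.
If the former is linear, then so is the latter.
\item If $\Ex'$ has a refutation of width at most $Lw$ and depth $D$, then $\Ex$ has a refutation of width at most $32L$ and depth at most $7L(D+1)$.
\end{enumerate}
The degree of the polynomial is an absolute constant.
\end{theorem}

We first rewrite $\Ex$ so that its axioms only translate addresses.
We then implement each family of such axioms by a gadget of polynomial size.

\subsection{Programs as translation systems}

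\begin{definition}[Translation system]
A \emph{translation system} has a set of \emph{nodes}, and a variable $y_q(f)$ for each node $q$ and address $f$.
Its axioms are given by \emph{schemes}.
A scheme $\tau$ consists of a space $U\in\{0,\Sigma,\theta\Sigma,\F\}$, at most three pairs $(q_j,b_j)$ of a node and an address, and a bit $\beta$.
It contributes the axioms
\[
\tau(f)=\sum_j y_{q_j}(f+b_j)+\beta\bot\qquad(f\in\Ad_U).
\]
We allow $\beta=1$ only if $U=0$ and there is a single pair.
\end{definition}

A scheme cannot test one cell of a tape directly.
Instead, we let every step of the program move the tape between the two \emph{tracks} $\Ad_\Sigma$ and $\Ad_{\theta\Sigma}$.
The move can be completed only if the scanned symbol was guessed correctly.

\begin{lemma}\label{lem:trans}
In time polynomial in $|Q|\cdot|\Sigma|$, one can compute the schemes of a translation system $\Ex^\circ$ such that:
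\begin{enumerate}[label=(\roman*)]
\item After a renaming of variables, every axiom of $\Ex$ has a linear derivation of width at most $3$ from $\Ex^\circ$.
\item Some substitution sends every axiom of $\Ex^\circ$ to an axiom of $\Ex$ or to zero.
\end{enumerate}
\end{lemma}
\begin{proof}
After every step of the program, insert a step that leaves the tape unchanged, using a fresh copy of each state.
Put $\mu(q)=1$ for the original states and $\mu(q)=\theta$ for the copies.
Then $\mu$ alternates along transitions.
We represent the configuration $(q,a)$ by the variable $y_q(\mu(q)a)$.

For a transition $(q,\sigma)\mapsto(q',\sigma')$, let $i=i(q)$, $\mu=\mu(q)$ and $\mu'=\mu(q')$.
Introduce a fresh node $r$ and the \emph{binary axioms}
\begin{align}
&y_q(f)+y_r(f) &&\text{for }f\in\Ad_{\mu\Sigma},\label{eq:entry}\\
&y_r(f)+y_r\big(f+(\mu+\mu')\alpha Z^j\big) &&\text{for }f\in\Ad,\label{eq:loop}\\
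&y_r\big(f+(\mu\sigma+\mu'\sigma')Z^i\big)+y_{q'}(f) &&\text{for }f\in\Ad_{\mu'\Sigma}.\label{eq:exit}
\end{align}
There is one scheme~\eqref{eq:loop} for each $\alpha\in\Sigma\setminus\{0\}$ and each cell $j\ne i$.
Finally, add
\begin{equation}\label{eq:rest}
y_{s_1}(f)+y_{s_2}(f)+y_{s_3}(f)\ \ (f\in\Ad_\Sigma),\qquad y_\halt(0)+\bot,\qquad y_\halt(1).
\end{equation}

View the binary axioms as edges of a graph on the variables.
Let $W$ be the space of tapes whose $i$-th cell is zero.
The edges~\eqref{eq:loop} connect the variables of $r$ exactly along the cosets of $(\mu+\mu')W$.
Since $\mu$ and $\mu'$ are linearly independent over $\Sigma$, each coset meets at most one edge~\eqref{eq:entry} and at most one edge~\eqref{eq:exit}.
The edges coming from $(q,a)$ and $(q',a')$ meet the same coset if and only if
\[
\mu(a+\sigma Z^i)+\mu'(a'+\sigma'Z^i)\in(\mu+\mu')W .
\]
This means that $a+\sigma Z^i=a'+\sigma'Z^i\in W$, that is, the transition takes $(q,a)$ to $(q',a')$.

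So two configurations lie in one component exactly when they are joined by steps of the program, taken in either direction.
Each configuration has at most one successor, and a halting one has none.
Therefore each component contains at most one halting configuration.

For (ii), send all variables in the component of $(\halt,a)$ to $\langle a\rangle$, and send the remaining variables to $0$.
The ternary axiom with $f=e$ becomes the $e$-th axiom of $\Ex$, and all other axioms become zero.

For (i), rename each variable $\langle a\rangle$ to $y_\halt(a)$.
Start with the ternary axiom for $e$.
By adding binary axioms along a path, move each term $y_{s_j}(e)$ to $y_\halt(a_j(e))$.
Then use the last two axioms of~\eqref{eq:rest} for the terms with $a_j(e)\in\{0,1\}$.
\qed\end{proof}

\subsection{Tubes}

We now define $\Ex'$.
For every node $q$ of $\Ex^\circ$, it has \emph{storage variables} $x_q(t,u)$ with $(t,u)\in T\times\F$.
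The variable $y_q(f)$ is \emph{stored} as $\sum_{t\in T}x_q(t,f(t))$.

Fix $t_0\in T$.
For a scheme $\tau$, let $\Omega_\tau=T\times U$.
The \emph{attachment} of $\omega=(t,u)\in\Omega_\tau$ is
\[
\att_\tau(\omega)=\sum_j x_{q_j}\big(t,u+b_j(t)\big)+\beta\cdot\mathbf 1\{t=t_0\}\cdot\bot .
\]
It has size at most three.
Extend $\att_\tau$ linearly to subsets of $\Omega_\tau$.
Then $\att_\tau([f])$ is the stored version of the axiom $\tau(f)$.

We want $\att_\tau(c)$ to be derivable for codewords $c$, and we want every other use of the attachments to leave a trace.
For this, we send $c$ through a long sequence of parity checks.

\begin{definition}[Tube]
Let $h_1,\dots,h_R\in\F_2^{\Omega_\tau}$, where $1\le R\le|\Omega_\tau|$, be parity checks that define the words of $\Co$ contained in $\Omega_\tau$.
Repeat this list $Lw+1$ times to obtain $h_1,\dots,h_N$.
The \emph{tube} of $\tau$ has \emph{private variables} $p_{i,\omega}$ and $z_i$ for $1\le i\le N$ and $\omega\in\Omega_\tau$.
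For each $\omega\in\Omega_\tau$ it has the axioms
\begin{align*}
&\att_\tau(\omega)+p_{1,\omega} &&\text{in layer }0,\\
&p_{i,\omega}+p_{i+1,\omega}+h_i(\omega)z_i &&\text{in layer }i\in\{1,\dots,N\},
\end{align*}
where $p_{N+1,\omega}=0$.
\end{definition}

The system $\Ex'$ is the union of the tubes of all schemes, with disjoint private variables.
As $L,d\le w\le|\Sigma|$, it is computable in time polynomial in $|Q|\cdot|\Sigma|$.

A set $S$ of axioms of $\Ex'$ selects a word $c_{\tau,i}(S)\subseteq\Omega_\tau$ in each layer $i$ of each tube $\tau$.
In the sum of $S$:
\begin{itemize}
\item the variable $p_{i,\omega}$ of $\tau$ occurs exactly if $\omega\in c_{\tau,i-1}(S)+c_{\tau,i}(S)$;
\item the variable $z_i$ of $\tau$ occurs exactly if $c_{\tau,i}(S)$ violates $h_i$;
\item the part outside the private variables is $\sum_\tau\att_\tau(c_{\tau,0}(S))$.
\end{itemize}

\begin{lemma}\label{lem:tube}
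Suppose that the sum of $S$ contains $B_\tau\le Lw$ private variables of the tube $\tau$.
Then there is a word $\Gamma_\tau(S)\in\Co$ contained in $\Omega_\tau$ such that
$|\Gamma_\tau(S)+c_{\tau,0}(S)|\le B_\tau$.
\end{lemma}
\begin{proof}
Split the layers $1,\dots,N$ into $Lw+1$ blocks of $R$ consecutive layers.
For some block, no variable $p_{i,\omega}$ or $z_i$ with $i$ in the block occurs in the sum.
Throughout this block, the word $c_{\tau,i}(S)$ is constant and satisfies every check, so it is a codeword.
Its distance from $c_{\tau,0}(S)$ is at most $\sum_i|c_{\tau,i-1}(S)+c_{\tau,i}(S)|\le B_\tau$.
\qed\end{proof}

The words $\Gamma_\tau(S)$ may be dense, since they accumulate everything that has passed through the tube.
We therefore never decode them.
We decode only their changes in one step, and the sum of their attachments.

\paragraph{Proof of Theorem~\ref{thm:cond}.}
For (i), consider an axiom $\tau(f)$ of $\Ex^\circ$.
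Add the axioms of the tube indexed by $\omega\in[f]$, one layer after another.
Since $[f]$ is a codeword, the total is $\att_\tau([f])$.
Every partial sum has an attachment part of size at most $3w$, at most $w$ variables $p_{i,\omega}$, and at most one variable $z_i$.
So its size is at most $5w$.
By Lemma~\ref{lem:trans}(i), the system $\Ex^\circ$ has a refutation of width at most $c+3$, linear if the given one is.
Storing its lines and deriving its axioms as above gives width at most $(c+3)w+5w$, and preserves linearity.

For (ii), put $K=Lw$ and take a refutation of $\Ex'$ of width at most $K$.
For a line $\lambda$ with chain $S$, fix words $\Gamma_\tau(S)$ by Lemma~\ref{lem:tube} and define
\[
\rho(\lambda)=\sum_\tau\att_\tau(\Gamma_\tau(S)).
\]
Let $B=\sum_\tau B_\tau$ be the number of private variables in $\lambda$.
Then $\rho(\lambda)$ differs from the rest of $\lambda$ by at most $B$ attachments.
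Hence
\begin{equation}\label{eq:rho}
|\rho(\lambda)|\le(K-B)+3B\le3K,\qquad\text{and}\qquad\rho(\lambda)=\lambda\ \text{ if }B=0 .
\end{equation}

A form $\rho$ in the storage variables and $\bot$ consists of one word $\rho_q$ for each node $q$, and a bit $\rho_\bot$.
If all the words $\rho_q$ are light, we define
\[
\Dec(\rho)=\sum_q\ \sum_{f\in\dec(\rho_q)}y_q(f)\;+\;\rho_\bot\bot .
\]
Each word $\rho(\lambda)_q$ is a sum of translates of codewords, so it lies in $\Co$.
By~\eqref{eq:rho} it is light.
Lemma~\ref{lem:dec}(i) gives $|\Dec\rho(\lambda)|\le6L+1$.

\emph{Claim.} If $\lambda=\lambda_1+\lambda_2$ is a step of the refutation, then $\Dec\rho(\lambda)$ is the sum of $\Dec\rho(\lambda_1)$, $\Dec\rho(\lambda_2)$ and at most $6L$ axioms of $\Ex^\circ$.
If $\lambda$ is an axiom, then $\Dec\rho(\lambda)$ is a sum of at most $6L$ axioms of $\Ex^\circ$.

In the first case, let $S,S_1,S_2$ be the three chains, and put
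\[
\gamma_\tau=\Gamma_\tau(S)+\Gamma_\tau(S_1)+\Gamma_\tau(S_2)\in\Co .
\]
The words $c_{\tau,0}$ of the three chains sum to zero.
So Lemma~\ref{lem:tube} gives $\sum_\tau|\gamma_\tau|\le3K$, and we have
\begin{equation}\label{eq:step}
\rho(\lambda)=\rho(\lambda_1)+\rho(\lambda_2)+\sum_\tau\att_\tau(\gamma_\tau).
\end{equation}
In the second case, put $\gamma_\tau=\Gamma_\tau(S)$ and $\lambda_1=\lambda_2=0$.
Then~\eqref{eq:step} holds as well, and $\sum_\tau|\gamma_\tau|\le1+K\le3K$.

At each node $q$, the right side of~\eqref{eq:step} is a sum of codewords, namely $\rho(\lambda_1)_q$, $\rho(\lambda_2)_q$ and the translates $\gamma_\tau^{\,b_j}$ with $q_j=q$.
Their total size is at most $3K+3K+9K\le16Lw$.
By Lemma~\ref{lem:dec}(iii) we may decode them separately, which gives
\[
\Dec\rho(\lambda)=\Dec\rho(\lambda_1)+\Dec\rho(\lambda_2)+\sum_\tau\ \sum_{f\in\dec(\gamma_\tau)}\tau(f).
\]
The coefficients of $\bot$ also agree here.
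Indeed, if $\beta=1$ then $U=0$, and as $P_0$ is constant, $\gamma_\tau$ is either empty or equal to $[0]$.
So $(t_0,0)\in\gamma_\tau$ holds exactly when $0\in\dec(\gamma_\tau)$.
By Lemma~\ref{lem:dec}(ii), every $\tau(f)$ in the sum is an axiom.
By Lemma~\ref{lem:dec}(i), there are at most $6K/w=6L$ of them.
This proves the claim.

By~\eqref{eq:rho}, the zero line decodes to zero and the last line decodes to $\bot$.
Adding the axioms of the claim one at a time, we obtain a refutation of $\Ex^\circ$.
Its width is at most $2(6L+1)+18L\le32L$, and its depth is at most $(6L+1)(D+1)$.
Lemma~\ref{lem:trans}(ii) turns it into the required refutation of $\Ex$.
\qed

\section{Hardness of Graph Recognition}\label{sec:hard}

In this section, we construct systems with a large gap in refutation width and condense them.
We begin by combining Theorem~\ref{thm:cond} with Proposition~\ref{prop:graphs} and the quantitative characterization of WL from Section~\ref{sec:prelim}.

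\begin{lemma}\label{lem:pipe}
In the setting of Theorem~\ref{thm:cond}, one can compute graphs $G$ and $H$ of equal order, in time polynomial in $|Q|\cdot|\Sigma|$, such that:
\begin{enumerate}[label=(\roman*)]
\item If $\Ex$ has a refutation of width at most $3$, then $\tw(G,H)\le22w$.
If this refutation is linear, then $\pw(G,H)\le22w$.
\item If $4K+5\le Lw$ and $K$-WL distinguishes $G$ and $H$ after $r$ rounds, then $\Ex$ has a refutation of width at most $32L$ and depth $\OO(LK(r+K))$.
\end{enumerate}
\end{lemma}

\subsection{Two sources of gaps}

\subsubsection{Bounded space.}
Consider a machine that works on input $x$ within $d\log|\Sigma|$ bits.
Let the program, started in $s_1$, clear its tape and run the machine.
It halts with tape $0$ if $x$ is accepted, and with tape $1$ otherwise.
Started in $s_2$ or $s_3$, it halts with tape $1$.
The only axiom presented is $\bot$ in the first case, and zero in the second.
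We call this the \emph{space system} of $x$.
It has a linear refutation of width $1$ if $x$ is accepted, and no refutation otherwise.

\subsubsection{Bounded time.}
A \emph{rule system} consists of a finite set of \emph{atoms}, some of which are \emph{facts}, a \emph{goal} atom, and \emph{rules} $A\leftarrow B_1,\dots,B_s$.
Here $1\le s\le3$, and the atoms of a rule are distinct.
The \emph{fan-out} is the largest number of rules having a common premise.
Facts have \emph{rank} $0$.
The rank of a rule is one more than the largest rank of its premises.
The rank of any other atom is the least rank of a rule that concludes it, and is $\infty$ if the atom is not derivable.

Parity equations have no direction, but rules do.
We encode rules so that they can be used narrowly only when their premises are already known.
Let $\Delta$ be a prime that is at least the fan-out.
For each atom $B$, assign distinct numbers $\nu(R,B)\in\F_\Delta$ to the rules $R$ with premise $B$.
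The \emph{$\Delta$-encoding} has a \emph{block} of variables $A[p]$, $p\in\F_\Delta^2$, for each atom $A$, and the following axioms.
\begin{itemize}
\item For each fact $A$ and each $p$, the axiom $A[p]$.
\item For the goal $A$, the \emph{goal axiom} $A[0,0]+\bot$.
\item For each rule $R\colon A\leftarrow B_1,\dots,B_s$ and each $p=(\alpha,\beta)$, a \emph{row} of axioms $g_{i-1}+g_i+v_i$, where $1\le i\le m=s\Delta$.
Here $v_1,\dots,v_m$ are the \emph{inputs}
\[
B_j[\xi,\ \nu(R,B_j)\xi^2+\alpha\xi+\beta]\qquad(1\le j\le s,\ \xi\in\F_\Delta).
\]
Further, $g_0=0$, the variables $g_1,\dots,g_{m-1}$ are private to the row, and $g_m=A[p]$ is its \emph{output}.
\end{itemize}
Distinct polynomials of degree at most two agree on at most two points.
So two distinct rows have at most two common inputs in each block.

\begin{lemma}\label{lem:rules}
If the goal is derivable, then the $\Delta$-encoding has a unit refutation of width at most $3$.
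Conversely, suppose that it has a refutation of width at most $\kappa$ and depth $D$, where $\Delta>7\kappa+1$.
Then the goal has rank at most $D$.
\end{lemma}
\begin{proof}
For the first statement, derive each variable of each derivable atom as a line, by induction on the rank.
Within a row, obtain $g_i$ by adding the lines $g_{i-1}$ and $v_i$ to the $i$-th axiom.
Finish with the goal axiom.

For the converse, call a row \emph{full} in a chain if the chain contains all its axioms, and \emph{partial} if it contains some but not all.
A partial row leaves one of its private variables in the line.
So each chain of the refutation has at most $\kappa$ partial rows.

We show by induction on $j$ that in the chain of a line of depth at most $j$, every full row belongs to a rule of rank at most $j$.
For $j=0$ there are no full rows.
Let $j\ge1$, and let $S=S_1+S_2$ be the chain of a sum of two lines of depth at most $j-1$.
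Suppose that a row of a rule of rank greater than $j$ is full in $S$.
This rule has a premise $B$ of rank at least $j$, and so $B$ is not a fact.

Every rule with premise or conclusion $B$ has rank at least $j$.
By induction, none of its rows is full in $S_1$ or in $S_2$.
Hence at most $2\kappa$ rows of such rules meet $S$.
Our full row has $\Delta$ inputs in the block of $B$.
Each of the other rows contains at most two of them, and the goal axiom contains at most one.
So at least $\Delta-4\kappa-1>\kappa$ of these inputs remain in the line, a contradiction.

The chain of the last line $\bot$ contains the goal axiom and has no partial row.
The variable of the goal axiom must cancel.
So either the goal is a fact, or it is a premise or the conclusion of a rule with a full row.
In each case its rank is at most $D$.
\qed\end{proof}

Fix a single-tape machine with tableau alphabet $\Lambda$, an input $x$, and a time bound $\Theta\ge|x|$.
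We may assume that the machine accepts by staying forever at its first cell, with a designated tableau symbol there.
Take an atom $(j,i,\gamma)$ for the statement that cell $i$ holds $\gamma\in\Lambda$ after $j\le\Theta$ steps.
The facts describe the initial configuration and the two boundary columns.
The rules derive each entry from the three entries above it.
The goal says that the machine has accepted at time $\Theta$.
By induction on $j$, the derivable atoms are exactly the true statements, and the fan-out is at most $3|\Lambda|^2$.

Given $L$, let $\Delta$ be the least prime above $\max(224L+1,\,3|\Lambda|^2)$.
We call the $\Delta$-encoding the \emph{time system} of $x$.
By Lemma~\ref{lem:rules}, it has a refutation of width at most $3$ if $x$ is accepted within $\Theta$ steps, and none of width at most $32L$ otherwise.

Its variables and axioms have names of $\OO(\log\Theta+\log\Delta)$ bits.
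From the name of an axiom, its terms are computed in linear space by comparisons, increments, arithmetic modulo $\Delta$ and a lookup in $x$.
Invalid names are mapped to the zero form.
So there is an absolute constant $c_1$ such that the time system is presented by a program whenever
\begin{equation}\label{eq:fit}
d\log|\Sigma|\ge c_1(\log\Theta+\log\Delta).
\end{equation}
The number of states is polynomial in $|x|$, $d$ and $\log|\Sigma|$, with an absolute degree.

\subsection{Proofs of the main results}

\paragraph{Proof of Theorem~\ref{thm:gap}.}
Fix a \cls{PSPACE}-complete language for (i), and an \cls{EXPTIME}-complete language for (ii).
Let $x$ be an input.
Choose a large $d\ge|x|$, bounded by a polynomial in $|x|$.
Put $L=d$ and $w=2^{22}d^3$, and let $\Sigma$ be the smallest field of characteristic two with at least $w$ elements.
For a suitable $d$, a program presents the space system of $x$ in case (i), and by~\eqref{eq:fit} the time system of $x$ in case (ii).

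Apply Lemma~\ref{lem:pipe} and put $k=22w$.
If $x$ is accepted, then $\pw(G,H)\le k$ in case (i), and $\tw(G,H)\le k$ in case (ii).
If $x$ is rejected, then in both cases $\tw(G,H)>\lfloor(Lw-5)/4\rfloor\ge kd/100$.
Since $n\le d^{\OO(1)}$, we have $d/100\ge n^\varepsilon$ for a constant $\varepsilon>0$ and all large $d$.
\qed

\medskip
Corollary~\ref{cor:sw} follows from Theorem~\ref{thm:gap}(i) and Proposition~\ref{prop:pspace}, as \cls{PSPACE} is closed under complement.

\paragraph{Proof of Theorem~\ref{thm:fixed}.}
Put
\[
w=\lfloor k/22\rfloor,\qquad L=200C,\qquad d=\lfloor w/(2^{22}L^2)\rfloor,\qquad a=\lfloor d/(2c_1)\rfloor .
\]
If $\delta$ is small and $k\ge C^2/\delta$, then $4Ck+5\le Lw$, and $d\ge a\ge c_2k/C^2$ for an absolute constant $c_2>0$.
So Lemma~\ref{lem:pipe}(ii) applies with $K=Ck$.
In each part below, all these numbers are fixed and the input grows.
We let $c_3$ denote a sufficiently large absolute constant.

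For (i), the time hierarchy theorem gives a language that is decided by a single-tape machine in time $m^a$, on large inputs of length $m$, but by no multitape machine in time $\OO(m^{a/4})$.
Choose $\Sigma$ with $m\le|\Sigma|<2m$, and let $\Theta=m^a$.
For large $m$, both~\eqref{eq:param} and~\eqref{eq:fit} hold.
Apply Lemma~\ref{lem:pipe} to the time system.
In time at most $m^{c_3}$, it yields graphs on $n\le m^{c_3}$ vertices.
They satisfy $\tw(G,H)\le k$ if the input is accepted, and $\tw(G,H)>Ck$ otherwise.
The supposed algorithm would thus decide the language in time $\OO(m^{c_3}+m^{c_3\delta k/C^2})$.
For small $\delta$, both exponents are at most $a/4$, a contradiction.

For (ii), ETH provides $\eta>0$ such that satisfiability of $3$-CNF formulas with $m$ variables is not decidable in time $\OO(2^{\eta m})$.
A machine with the formula as its input tries all assignments within $2m$ bits, for large $m$.
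Let $|\Sigma|=2^{\lceil2m/d\rceil}$, and apply Lemma~\ref{lem:pipe} to the space system.
For large $m$, the running time and $n$ are at most $2^{c_3m/d}$.
We get $\pw(G,H)\le k$ for satisfiable formulas, and $\tw(G,H)>Ck$ for the others.
Both $1/d$ and $\delta k/(C^2d)$ are at most $\delta/c_2$.
So the supposed algorithm would decide satisfiability in time $\OO(2^{c_3\delta m/c_2})$, which is impossible for small $\delta$.

For (iii), take $\Sigma$ and $\Theta=m^a$ as in (i).
Consider the rule system with the fact $A_0$, the rules $A_{j+1}\leftarrow A_j$ for $j<\Theta$, and the goal $A_\Theta$.
Let $\Delta$ be the least prime above $224L+1$.
The $\Delta$-encoding is presented by a program in the same way as a time system.
By Lemma~\ref{lem:rules}, it has a refutation of width at most $3$, and every refutation of width at most $32L$ has depth at least $\Theta$.
Lemma~\ref{lem:pipe} gives graphs on $m\le n\le m^{c_3}$ vertices that $k$-WL distinguishes.
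If $Ck$-WL distinguishes them after $r$ rounds, then $m^a=\OO(LCk(r+Ck))$.
For large $m$ this gives $r>m^{a/2}\ge n^{a/(2c_3)}\ge n^{\delta k/C^2}$.
\qed

\paragraph{Proof of Corollary~\ref{cor:sandwich}.}
We may assume that $C$ is an integer.
Put $k'=C(k+1)$.
If $\tw(G,H)\le k$, then $G\not\equiv_{k'}H$.
If $\tw(G,H)>2C^2k$, then $G\equiv_{k'}H$.
The same holds for every $k'$ with $C(k+1)\le k'\le2Ck$, and every sufficiently large $k'$ lies in such an interval.
Now apply Theorems~\ref{thm:gap}(ii) and~\ref{thm:fixed}(i).
\qed

\paragraph{Proof of Theorem~\ref{thm:parallel}.}
Let all graphs in $\mathcal F$ have treewidth at most $K$.
A monotone circuit with a given input is a rule system: true inputs are facts, a conjunction is one rule, a disjunction is two rules, and the output is the goal.
Choose a prime $\Delta$ that exceeds both the fan-out and $7(4K+5)+1$.
Apply Proposition~\ref{prop:graphs} directly to the $\Delta$-encoding.
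All this takes logarithmic space.
By Lemma~\ref{lem:rules}, a tree distinguishes the two graphs if the circuit evaluates to true, and $\tw(G,H)>K$ otherwise.
Monotone circuit evaluation is \cls{P}-complete and \cls{P} is closed under complement, so the first statement follows.

A minor-closed class of unbounded pathwidth contains all trees~\cite{RoSe}.
For a minor-closed class of bounded pathwidth, membership in $\cls{NC}^2$ is a theorem of \v{C}ern\'y and Seppelt~\cite{CS}.
\qed

\section{Conclusion}

Recognition by homomorphism counts follows the distinction between space and time.
Path-like counts give a \cls{PSPACE}-complete problem and tree-like counts an \cls{EXPTIME}-complete one, and both remain hard across a polynomial gap in the width.
The lower bounds therefore apply to a whole range of invariants, whichever way they are defined or computed.
The main tool is the condensation theorem.
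Its tubes reduce narrow derivations to additions of sparse codewords, and the power-sum code reads these as operations on a few addresses.

We have not optimized $\varepsilon$, and our exponent for fixed levels decays as $1/C^2$.
It remains open whether this decay can be avoided: is there an absolute $\delta>0$ such that distinguishing $\tw(G,H)\le k$ from $\tw(G,H)>K$ needs time $n^{\delta k}$ for all large $k$ and all $K\ge k$?
A positive answer along our lines would need a code that can still be decoded when many more than $w$ addresses are superposed.

\appendix

\section{Multiplicity Automata and a Proof of Proposition~\ref{prop:pspace}}

\begin{proof}
We may assume that both graphs have $n\ge1$ vertices.
Non-isomorphic graphs on $n$ vertices are distinguished by a graph on at most $n$ vertices~\cite{Lov}, so we may also assume $k\le n$.

Following~\cite{GRS,CS}, associate with $G$ a multiplicity automaton on the states $V(G)^{k+1}$, with all-one initial and final vectors.
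For each position $i$, it has a letter whose matrix indicates that two tuples agree outside position $i$.
For each pair $i\ne j$, it has a letter whose diagonal matrix indicates that the $i$-th and $j$-th entries are adjacent.
The value of a word is $\Hom(F,G)$ for a graph $F$ of pathwidth at most $k$ that depends only on the word.
Every graph of pathwidth at most $k$ arises in this way after adding isolated vertices.
Hence $\pw(G,H)>k$ holds exactly when the automata of $G$ and $H$ are equivalent.

The automata have size $n^{\OO(k)}$, and each of their entries is computable in polynomial space.
Equivalence of multiplicity automata is in $\cls{NC}^2$~\cite{Tze,CS}, so it is decidable in space polylogarithmic in their size.
This is polynomial in $n$.
\qed\end{proof}

\section{Parity Graphs and a Proof of Proposition~\ref{prop:graphs}}

\begin{proof}
Let $I$ be the incidence graph of the system, whose vertices are the axioms and the variables occurring in them.
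For $\beta\in\F_2$, define a graph $G_\beta$ as follows.
It has a vertex $(x,\alpha)$ for each variable $x$ and each $\alpha\in\F_2$.
It has a vertex $(e,a)$ for each axiom $e$ and each assignment $a$ to the variables of $e$ that makes $e$ zero when $\bot=\beta$.
The vertex $(e,a)$ is adjacent to $(x,a(x))$ for every variable $x$ of $e$.
Put $G=G_0$ and $H=G_1$.
Every axiom contains a variable, so the two graphs have the same number of vertices, which is at most $8s+8s$.

Every homomorphism $F\to G_\beta$ projects to a homomorphism $\varphi\colon F\to I$.
For such a $\varphi$, define a system $\Ex_\varphi$.
\begin{itemize}
\item A vertex $u$ with $\varphi(u)=x$ carries one variable $x^u$.
\item A vertex $v$ with $\varphi(v)=e$ carries a variable $x^v$ for each variable $x$ of $e$, and contributes the axiom $e$ written in these variables.
\item An edge $uv$ with $\varphi(u)=x$ and $\varphi(v)=e$ contributes the axiom $x^u+x^v$.
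\end{itemize}
The lifts of $\varphi$ to $G_\beta$ are the solutions of $\Ex_\varphi$ with $\bot=\beta$.
For $\beta=0$ they form a vector space.
For $\beta=1$ they form a coset of this space, or there are none.
Summing over $\varphi$, we see that $F$ distinguishes $G$ and $H$ if and only if $\bot$ lies in the span of $\Ex_\varphi$ for some $\varphi$.

For (i), unfold the refutation into a tree.
For each line $\lambda$ we build a graph $F_\lambda$, a homomorphism $\varphi\colon F_\lambda\to I$, and one \emph{port} $u$ with $\varphi(u)=x$ for each variable $x$ of $\lambda$.
We maintain that $\lambda$, written in the variables of the ports, lies in the span of $\Ex_\varphi$.
We also maintain a tree decomposition in which the ports lie in a common bag.

For zero, take the empty graph.
For an axiom $e$, take the star formed by $e$ and its variables, with one bag.
For a sum, take the disjoint union of the two graphs and identify ports that belong to the same variable.
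Join the two decompositions through a new bag that holds all the old ports, of which there are at most $2c$.
The ports whose variables survive in the sum are the new ports.

The graph of the last line distinguishes $G$ and $H$, and has treewidth at most $2c$.
In a linear refutation, each step instead appends one bag, consisting of the current ports and a star on at most five vertices.
This gives pathwidth at most $c+4$.
In a unit refutation, each step identifies at most one pair of vertices, so the graph is a forest.
Homomorphism counts multiply over components, so one of its trees distinguishes $G$ and $H$.

For (ii), choose $\varphi$ such that $\bot$ lies in the span of $\Ex_\varphi$.
Assign each axiom of $\Ex_\varphi$ to a node of the decomposition whose bag contains the vertex or the edge that contributes it.
For a node $b$, let $V_b$ be the space of forms in $\bot$ and the variables carried by its bag.
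Its dimension is at most $\kappa=4K+5$, and each of its elements has size at most $\kappa$.
Let $W_b$ consist of the elements of $V_b$ that are sums of axioms assigned to the subtree of $b$.
Then $\bot$ belongs to $W_b$ for the root $b$.

Take an element of $W_b$, and split its sum into the axioms assigned to $b$ and one part for each child $b'$.
A variable that occurs in the part of $b'$, and is not carried by the bag of $b$, occurs in no other part.
So it cancels within that part.
Every remaining variable of the part is carried by a vertex that lies both in the bag of $b$ and in a bag below it, hence also in the bag of $b'$.
Thus the part lies in $V_b\cap W_{b'}$.
By the dimension bound, our element is a sum of at most $\kappa$ such parts and axioms, and all partial sums lie in $V_b$.

By induction, if the subtree of $b$ has height $j$, then every element of $W_b$ has a derivation of width at most $\kappa$ and depth at most $\kappa(j+1)$.
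Finally, the substitution $x^u\mapsto x$ sends each axiom of $\Ex_\varphi$ to an original axiom or to zero.
It turns the derivation of $\bot$ at the root into the required refutation.
\qed\end{proof}

\end{document}
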